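# No P-points and no nowhere dense ultrafilters with 𝔭 arbitrarily large

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every regular uncountable $\lambda$ it is consistent that Martin's axiom holds for σ-linked posets and fewer than $\lambda$ dense sets, while there is no nowhere dense ultrafilter, and hence no P-point. In the model $\mathfrak p=\mathrm{add}(\mathcal N)=\mathfrak d=\lambda$, and the continuum can be any larger cardinal of cofinality at least $\lambda$. In particular, the nonexistence of P-points is consistent with $\mathfrak d>\aleph_1$. The proof builds a ccc Boolean algebra generically and uses no $\omega^\omega$-bounding argument.

## 1. Introduction

All ultrafilters are nonprincipal ultrafilters on $\omega$. Following Baumgartner [3], an ultrafilter $\mathcal U$ is *nowhere dense* if for every $F:\omega\to2^\omega$ there is $X\in\mathcal U$ with $F[X]$ nowhere dense. Every P-point is nowhere dense.

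A *measure* will mean a finitely additive probability measure on $\mathcal P(\omega)$ that vanishes on finite sets. It is a *P-measure* if every decreasing sequence $(A_n)$ has a pseudointersection of measure $\inf_n\mu(A_n)$. The two-valued P-measures are the P-points.

### Previous results

- Shelah proved that there may be no P-points (see [16]), and later that there may be no nowhere dense ultrafilters [15]. Mekler [13] did the same for P-measures. These models have $\mathfrak c=\aleph_2$.
- Chodounský and Guzmán [8] obtained models with no P-points and arbitrarily large continuum. A shorter proof is in [9].
- Cancino-Manríquez and Zapletal [6], in their solution of Isbell's problem, obtained models with no nowhere dense ultrafilters and arbitrarily large continuum.

To my knowledge, every previously known model without P-points satisfies $\mathfrak d=\aleph_1$. The known arguments capture a potential witness by an object from the ground model.

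Moreover, the usual ways of increasing $\mathfrak d$ produce P-points. Ketonen [12] showed that $\mathfrak d=\mathfrak c$ gives a P-point. So a model with $\mathfrak d>\aleph_1$ and no P-points must have $\mathfrak c\ge\aleph_3$, which excludes the usual countable support iterations. Finite support iterations produce P-points by means of P. E. Cohen's pathways, even when followed by random forcing [10, 1].

This is also the first obstacle in the well-known problem of whether there can be neither P-points nor Q-points, since $\mathrm{cov}(\mathcal M)=\mathfrak d$ gives a Q-point [7].

### New results

Let $\mathrm{MA}_{<\lambda}(\sigma\text{-linked})$ say that for every σ-linked poset and every family of fewer than $\lambda$ dense sets there is a filter meeting them all.

**Theorem 1.** *Let $\lambda$ be regular and uncountable with $\lambda^{<\lambda}=\lambda$, and let $\kappa>\lambda$ satisfy $\kappa^{<\lambda}=\kappa$. There is a cofinality-preserving forcing extension in which the following hold.*

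**(a)** $\mathfrak c=\kappa$.

**(b)** $\mathrm{MA}_{<\lambda}(\sigma\text{-linked})$ *holds, and* $\mathfrak p=\mathrm{add}(\mathcal N)=\mathfrak d=\lambda$.

**(c)** *There are functions $F_\alpha:\omega\to2^\omega$, for $\alpha<\kappa$, with the following property.*

> $(\star)$ *Suppose that $S\subseteq\kappa$ has size $\lambda^+$ and that, for each $\alpha\in S$, $X_\alpha\subseteq\omega$ and $F_\alpha[X_\alpha]$ is nowhere dense. Then $X_\alpha\cap X_\beta$ is finite for some distinct $\alpha,\beta\in S$.*

**(d)** *There are no nowhere dense ultrafilters, no P-points and no P-measures.*

The range of values is optimal. Under GCH the hypotheses on $\kappa$ say that $\kappa>\lambda$ and $\mathrm{cf}(\kappa)\ge\lambda$. The first condition is necessary by Ketonen's theorem, and the second because $\mathrm{cf}(\mathfrak c)\ge\mathfrak p$.

**Corollary 2.** *In the model of Theorem 1, every atomless σ-centered forcing adds a Cohen real. No extension of this model by a measure algebra contains a P-point. In particular, the nonexistence of P-points is consistent with*
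$$\aleph_1=\mathrm{cov}(\mathcal M)<\mathfrak b=\mathfrak d<\mathfrak c .$$

Thus the inequalities $\mathrm{cov}(\mathcal M)<\mathfrak d<\mathfrak c$, which a model with neither P-points nor Q-points must satisfy, can hold without P-points. That problem itself is not solved here, since all our models have Q-points. I also do not know whether the full $\mathrm{MA}_{\aleph_1}$ implies that there is a P-point.

### Method

We force a ccc algebra by approximations of size less than $\lambda$. Each approximation carries automorphisms that apply a homeomorphism of $2^\omega$ to a tail of one of the sequences $F_\alpha$. We require every nonzero element to be compatible with infinitely many of its images under such automorphisms.

The main lemma amalgamates two isomorphic approximations so that a given set with nowhere dense image is almost disjoint from its copy. The recurrence requirement survives because a finite union of nowhere dense sets can be moved off itself by a homeomorphism.

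Forcing a ccc poset by small approximations is a known technique (see, for example, [11]). Amalgamating forcings in the presence of automorphisms goes back to Shelah [14]. Changing a tail of a generic sequence is the idea behind the Silver forcing argument of [8].

Throughout, stronger conditions are smaller, and $P^+=P\setminus\{0\}$ for a Boolean algebra $P$. Standard facts on cardinal invariants are in [2].

## 2. The forcing

### The group

Fix a countable group $G$ of homeomorphisms of $2^\omega$ that contains an element without fixed points and satisfies

$$\text{for every clopen }D\ne2^\omega\text{ there is }h\in G\text{ with }h[D]\cap D=\emptyset.\tag{1}$$

Such a group exists, because any nonempty proper clopen set can be exchanged with its complement. By (1), every $G$-orbit is dense.

Let $\Lambda$ be the countable group of eventually constant sequences in $G^\omega$, and put
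$$\Gamma=\bigoplus_{\alpha<\kappa}(\Lambda\times\mathbb Z).$$
For $\gamma\in\Gamma$, write $\gamma_\alpha\in\Lambda$ for the $\Lambda$-component of $\gamma(\alpha)$. For $a\subseteq\kappa$, let $\Gamma_a$ be the subgroup of elements supported in $a$. The factors $\mathbb Z$ are auxiliary and are used only in Step 3 of Lemma 5.

For $\alpha<\kappa$, $g\in G$ and $k<\omega$, the *flip* $\tau(\alpha,g,k)\in\Gamma_{\{\alpha\}}$ has $\mathbb Z$-component $0$. Its $\Lambda$-component is the identity at places $j<k$ and is $g$ at places $j\ge k$.

### Systems

A *system* consists of a set $a\in[\kappa]^{<\lambda}$ and a Boolean algebra $P$ with $2\le|P|<\lambda$, equipped as follows.

**(S1)** $\Gamma$ acts on $P$ by automorphisms, and $\Gamma_{\kappa\setminus a}$ acts trivially.

**(S2)** For $\alpha\in a$ and $k<\omega$ we are given a Boolean homomorphism $C\mapsto[\alpha,k,C]$ from the clopen algebra of $2^\omega$ to $P$, such that
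$$\gamma[\alpha,k,C]=[\alpha,k,\gamma_\alpha(k)[C]].$$

**(S3)** (*Recurrence.*) For all $p\in P^+$, $\alpha\in a$ and $g\in G$, there are infinitely many $k$ with $p\wedge\tau(\alpha,g,k)p>0$.

Let $\dot F_\alpha$ be the $P$-name for a function $\omega\to2^\omega$ such that $[\alpha,k,C]$ is the Boolean value of "$\dot F_\alpha(k)\in C$". The group acts on names as usual, and it is forced that
$$(\gamma\dot F_\alpha)(k)=\gamma_\alpha(k)^{-1}(\dot F_\alpha(k)).\tag{2}$$

### Charts

A chart is a witness to the ccc that will survive amalgamation.

Fix a system $(a,P)$. Let $J$ be a $\Gamma$-set in which the stabilizer of each $j\in J$ is $\Gamma_{\kappa\setminus s_j}$ for some $s_j\subseteq a$. These subgroups are normal, so $s_{\gamma j}=s_j$.

A *stem* is a pair $t=(o,c)$, where

- $o$ is a finite partial function from $a$ to $\Lambda$;
- $c$ is a finite partial function from $J$ to $\omega\times\lambda$.

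The first coordinate of $c(j)$ is its *colour*. The group acts on stems by
$$(\gamma o)(\alpha)=\gamma_\alpha o(\alpha),\qquad(\gamma c)(\gamma j)=c(j).$$

Finitely many stems $(o_l,c_l)$ are *coherent* if

- any two of the $o_l$ agree on their common domain; and
- for each $j\in J$, the set $\{c_l(j):j\in\operatorname{dom}c_l\}$ has at most two elements, and they have the same colour.

A *chart* for the system is a pair $(J,\Sigma)$, with $J$ as above, where $\Sigma$ is a $\Gamma$-invariant set of pairs $(p,t)$, with $p\in P^+$ and $t$ a stem, such that:

**(C1)** The set $\{p:\exists t\ (p,t)\in\Sigma\}$ is dense in $P^+$.

**(C2)** If finitely many pairs $(p_l,t_l)\in\Sigma$ have coherent stems, then $\bigwedge_lp_l>0$.

A system with a chart is ccc. Indeed, $\Lambda$ and the set of colours are countable, so by the Δ-system lemma any uncountable sequence of stems has two coherent terms.

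A chart $(J',\Sigma')$ *contains* $(J,\Sigma)$ if $J$ is a $\Gamma$-subset of $J'$ and $\Sigma\subseteq\Sigma'$.

### The poset ℚ

For an element $p$ of a system, let
$$s(p)=\{\alpha:\Gamma_{\{\alpha\}}\text{ does not fix }p\}\subseteq a.$$
Since $\Gamma$ is a direct sum, $\Gamma_{\kappa\setminus s(p)}$ fixes $p$.

A *condition* $q\in\mathbb Q$ is a system $(a_q,P_q)$ that has a chart, and in which each element $p$ is literally a pair $(s(p),i)$ with $i<\lambda$. We fix $0=(\emptyset,0)$ and $1=(\emptyset,1)$. This naming convention serves only the Δ-system argument. When we extend a condition, we always rename the new elements to comply with it.

Put $q'\le q$ if

- $a_q\subseteq a_{q'}$, and $P_q$ is a regular subalgebra of $P_{q'}$;
- the action and the elements $[\alpha,k,C]$ of $q'$ extend those of $q$; and
- every chart for $q$ is contained in a chart for $q'$.

The two-element algebra with $a=\emptyset$ is a condition. A decreasing sequence of conditions is *continuous* if each term with limit index is the union of the earlier terms.

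**Lemma 3.** *The union of a continuous decreasing sequence of length less than $\lambda$ is a condition below all its terms. Hence the intersection of fewer than $\lambda$ dense open subsets of $\mathbb Q$ is dense.*

*Proof.* The union is a system, since $\lambda$ is regular. A maximal antichain in one algebra of the sequence is maximal in all later ones, and so in their union. A chart for any term can be extended recursively along the sequence, taking unions at limit stages. Here we use that an increasing union of charts is a chart for the union of the systems. The second assertion follows by meeting the dense sets one at a time along a continuous sequence. ∎

Suppose that $L$ is a preorder of size less than $\lambda$ on which $\Gamma$ acts. The *algebra of $L$* is the subalgebra of its Boolean completion generated by the image of $L$. It has size less than $\lambda$, it inherits the action, and the image of $L$ is dense in it. So recurrence and the chart axioms can be checked in $L$.

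## 3. Adding coordinates and generic filters

**Lemma 4.** *Let $q=(a,P)\in\mathbb Q$.*

1. *For every $\alpha<\kappa$ there is $q'\le q$ with $\alpha\in a_{q'}$.*
2. *Let $0<\nu<\lambda$, and let $\dot R$ be a $P$-name for a σ-linked preorder on $\nu$. There is $q'\le q$ such that $P_{q'}$ adds an $\dot R$-generic filter over $V^P$.*

*Proof.* (1) Assume $\alpha\notin a$. Let $L$ be the product of $P^+$ with the poset of nonempty clopen subsets of $(2^\omega)^\omega$. The group $\Lambda$ acts coordinatewise on this space. Put $\gamma(p,E)=(\gamma p,\gamma_\alpha E)$, and let $[\alpha,k,C]$ be given by the clopen set $\{x:x(k)\in C\}$.

Recurrence at coordinates in $a$ is inherited from $P$. At $\alpha$ it holds because $\tau(\alpha,g,k)$ fixes $(p,E)$ for all large $k$.

Fix $z\in(2^\omega)^\omega$. Its $\Lambda$-orbit is dense. Given a chart $(J,\Sigma)$ for $q$, add to $\Sigma$ all pairs
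$$\big((p,E),\,(o\cup\{(\alpha,u)\},c)\big)\quad\text{with }(p,(o,c))\in\Sigma,\ u\in\Lambda,\ uz\in E.$$
The result is invariant and satisfies (C1). In a coherent family all the new pairs have the same $u$, so all their sets $E$ contain $uz$. This gives (C2).

(2) Fix a name $\dot\chi$ for a function $\nu\to\omega$ whose fibres are linked in $\dot R$. We force with the finite support product of all the translates $\gamma\dot R$, for $\gamma\in\Gamma_a$.

Explicitly, $L$ consists of the pairs $(p,f)$ with $p\in P^+$ and $f$ a finite partial function from $\Gamma_a$ to $\nu$. Put $(p',f')\le(p,f)$ if $p'\le p$, $\operatorname{dom}f\subseteq\operatorname{dom}f'$, and
$$p'\Vdash f'(\gamma)\le_{\gamma\dot R}f(\gamma)\quad\text{for all }\gamma\in\operatorname{dom}f.$$
The map $p\mapsto(p,\emptyset)$ is a complete embedding. The factor indexed by the identity adds the required filter.

Let $\Gamma$ act on $\Gamma_a$ by projection followed by left multiplication. Put $\delta(p,f)=(\delta p,\delta f)$, where $(\delta f)(\delta\gamma)=f(\gamma)$. This is an action by automorphisms of $L$.

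For recurrence, let $\alpha\in a$ and $g\ne1$. The flips $\tau=\tau(\alpha,g,k)$ are distinct for distinct $k$, so $f$ and $\tau f$ have disjoint domains for all but finitely many $k$. For infinitely many of these $k$ we have $p\wedge\tau p>0$. Then $(p\wedge\tau p,\,f\cup\tau f)$ extends both $(p,f)$ and $\tau(p,f)$.

Given a chart $(J,\Sigma)$ for $q$, let $J'$ be the disjoint union of $J$ and $\Gamma_a$. Add to $\Sigma$ all pairs $((p,f),(o,c\cup d))$ such that

- $(p,(o,c))\in\Sigma$ and $\operatorname{dom}d=\operatorname{dom}f$;
- for each $\gamma\in\operatorname{dom}f$ we have $d(\gamma)=(n,f(\gamma))$, where $p\Vdash(\gamma\dot\chi)(f(\gamma))=n$.

The result is invariant and satisfies (C1). In a coherent family, the $P$-parts have a nonzero meet $p$. At each index $\gamma$ at most two elements of $\nu$ occur, and $p$ forces that they lie in the same linked subset of $\gamma\dot R$. Strengthening $p$ finitely many times to decide common extensions gives a lower bound. This proves (C2). ∎

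## 4. The amalgamation lemma

Let $q=(a,P)$ and $q'=(a',P')$ be conditions, and put $\rho=a\cap a'$. They are *twins* if there are

- an involution $\pi$ of $\kappa$ that exchanges $a\setminus\rho$ with $a'\setminus\rho$ and fixes all other points, and
- a Boolean isomorphism $p\mapsto p'$ from $P$ onto $P'$,

such that
$$\gamma(p')=((\gamma\circ\pi)p)',\qquad[\beta,k,C]'=[\pi\beta,k,C],\qquad p'=p\ \text{ whenever }s(p)\subseteq\rho.$$
By the naming convention, $P\cap P'=\{p\in P:s(p)\subseteq\rho\}$. We write $\dot X'$ for the image of a $P$-name $\dot X$ under the isomorphism.

**Lemma 5.** *Let $q,q'$ be twins, let $\alpha\in a\setminus\rho$, and let $p_0\in P^+$. Suppose that $P$ forces that $\dot X\subseteq\omega$ and that $\dot F_\alpha[\dot X]$ is nowhere dense. Then there are $q''\le q,q'$ and a nonzero $e\le p_0\wedge p_0'$ in $P_{q''}$ forcing that $\dot X\cap\dot X'$ is finite.*

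*Proof.* Put $b=a\setminus\rho$ and
$$\mathcal Y=\{\gamma(\dot X\setminus m):\gamma\in\Gamma_a,\ m<\omega\}.$$
This is a $\Gamma_a$-invariant set of fewer than $\lambda$ names. Each $\gamma_\alpha$ takes only finitely many values. So by (2), $\dot F_\alpha[\dot Y]$ is forced to be nowhere dense for every $\dot Y\in\mathcal Y$.

For a ground-model sequence $(C_j)_{j<\omega}$ of clopen sets, write $\dot Y\sqsubset(C_j)_j$ for the statement "$\dot F_\alpha(j)\in C_j$ for all $j\in\dot Y$". By (2),
$$r\Vdash\dot Y\sqsubset(C_j)_j\quad\Longrightarrow\quad\gamma r\Vdash\gamma\dot Y\sqsubset(\gamma_\alpha(j)[C_j])_j.\tag{3}$$
Say that $r\in P^+$ *separates* $\dot Y$ from $\dot Z$ if, for some such sequence, $r$ forces both
$$\dot Y\sqsubset(C_j)_j\quad\text{and}\quad\dot Z\sqsubset(2^\omega\setminus C_j)_j.$$
This relation is symmetric in the two names, and it implies $r\Vdash\dot Y\cap\dot Z=\emptyset$. By (3), it is preserved when the same $\gamma$ is applied to $r$, $\dot Y$ and $\dot Z$.

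**Step 1. The amalgam.** Consider triples $\ell=(p,\bar p,\Pi)$ with $p,\bar p\in P$ and $\Pi\subseteq\mathcal Y\times\mathcal Y$ finite. A *witness* for $\ell$ is a pair $(w,r)\in\Gamma_b\times P^+$ such that

- $r\le p\wedge w\bar p$; and
- $r$ separates $\dot Y$ from $w\dot Z$ for every $(\dot Y,\dot Z)\in\Pi$.

Let $L$ be the set of triples that have a witness. A triple is strengthened by decreasing $p$ and $\bar p$ and increasing $\Pi$. The witness is not part of the triple, and it may change under strengthening.

The *formal meet* of finitely many triples is obtained by taking meets in the first two coordinates and the union in the third. Finitely many elements of $L$ have a common lower bound exactly when their formal meet has a witness.

For $\gamma\in\Gamma$, let $\gamma^0,\gamma^1\in\Gamma_a$ be the restrictions to $a$ of $\gamma$ and of $\gamma\circ\pi$, respectively. They agree on $\rho$. Define
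$$\gamma(p,\bar p,\Pi)=\big(\gamma^0p,\ \gamma^1\bar p,\ \{(\gamma^0\dot Y,\gamma^1\dot Z):(\dot Y,\dot Z)\in\Pi\}\big).$$
If $(w,r)$ is a witness for $\ell$, then
$$\big(\gamma^0w(\gamma^1)^{-1},\ \gamma^0r\big)\tag{4}$$
is a witness for $\gamma\ell$. So $\Gamma$ acts on $L$, and coordinates outside $a\cup a'$ act trivially.

The construction is symmetric in the two twins. The map $(p,\bar p,\Pi)\mapsto(\bar p,p,\Pi^{-1})$ is an automorphism of $L$, since it turns a witness $(w,r)$ into the witness $(w^{-1},w^{-1}r)$. It exchanges the actions of $\gamma$ and $\gamma\circ\pi$.

Define $i_0,i_1:P^+\to L$ by
$$i_0(p)=(p,1,\emptyset),\qquad i_1(p)=(1,p,\emptyset).$$
These maps preserve order and incompatibility. Suppose $(w,r)$ is a witness for $\ell$. If $0<u\le r$, then $(w,u)$ witnesses that $\ell$ is compatible with $i_0(u)$. If $0<u\le w^{-1}r$, then $(w,wu)$ witnesses that $\ell$ is compatible with $i_1(u)$. Thus $i_0$ and $i_1$ are complete embeddings. They induce regular Boolean embeddings of $P$ into the algebra $P''$ of $L$.

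We have $i_0(p)\wedge i_1(\bar p)>0$ exactly when $p\wedge w\bar p>0$ for some $w\in\Gamma_b$. Applying this to complements, we see that $i_0(p)=i_1(\bar p)$ exactly when $p=w\bar p$ for all $w\in\Gamma_b$. Equivalently, $p=\bar p$ and $s(p)\subseteq\rho$.

We may therefore identify $p\in P$ with $i_0(p)$ and $p'\in P'$ with $i_1(p)$. Then $(a\cup a',P'')$ satisfies (S1) and (S2), and its structure extends that of both twins.

**Step 2. Recurrence.** Let $\ell=(p,\bar p,\Pi)$ have the witness $(w,r)$, let $\beta\in a\cup a'$, and let $g\in G$. By symmetry we may assume $\beta\in a$. Write $\tau=\tau(\beta,g,k)$. We must show that $\ell$ and $\tau\ell$ are compatible for infinitely many $k$.

*Case 1: $\beta\in\rho$.* Here $\tau^0=\tau^1=\tau$ commutes with $w$, so by (4) the pair $(w,\tau r)$ is a witness for $\tau\ell$. Whenever $r\wedge\tau r>0$, the pair $(w,r\wedge\tau r)$ is a witness for the formal meet.

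In the remaining cases $\beta\in b$, and the formal meet of $\ell$ and $\tau\ell$ is
$$\big(p\wedge\tau p,\ \bar p,\ \Pi\cup\{(\tau\dot Y,\dot Z):(\dot Y,\dot Z)\in\Pi\}\big).\tag{5}$$

*Case 2: $\beta\in b\setminus\{\alpha\}$.* Here $\tau_\alpha$ is trivial. By (3), if $r\Vdash\dot Y\sqsubset(C_j)_j$ then $\tau r\Vdash\tau\dot Y\sqsubset(C_j)_j$. So $(w,r\wedge\tau r)$ is a witness for (5) whenever $r\wedge\tau r>0$.

*Case 3: $\beta=\alpha$.* We first change the witness. A finite union of nowhere dense sets is nowhere dense. So after strengthening $r$ there is a clopen $D\ne2^\omega$ such that, for all $(\dot Y,\dot Z)\in\Pi$,
$$r\Vdash\dot F_\alpha[\dot Y]\ \cup\ g[\dot F_\alpha[\dot Y]]\ \cup\ \dot F_\alpha[w\dot Z]\ \subseteq\ D.$$
Choose $h\in G$ with $h[D]\cap D=\emptyset$. By recurrence in $P$, choose $\sigma=\tau(\alpha,h,m)$ such that $r_1=r\wedge\sigma r>0$. Then $r_1\le p\wedge\sigma w\bar p$.

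By recurrence again, there are infinitely many $k\ge m$ with $r_1\wedge\tau r_1>0$. We claim that for each such $k$, the pair $(\sigma w,\ r_1\wedge\tau r_1)$ is a witness for (5). Only separation needs checking.

Fix $(\dot Y,\dot Z)\in\Pi$, and let $r$ separate $\dot Y$ from $w\dot Z$ by means of $(C_j)_j$. Put
$$D_j=\begin{cases}C_j&j<m,\\ D&j\ge m,\end{cases}\qquad\qquad E_j=\begin{cases}C_j&j<m,\\ D\cap g^{-1}[D]&j\ge m.\end{cases}$$
Then $r\Vdash\dot Y\sqsubset(E_j)_j$. Since $k\ge m$, both $E_j$ and $\tau_\alpha(j)[E_j]$ are contained in $D_j$. By (3), $r_1\wedge\tau r_1$ forces
$$\dot Y\sqsubset(D_j)_j\quad\text{and}\quad\tau\dot Y\sqsubset(D_j)_j.$$
On the other hand, $r$ forces that each $j\in w\dot Z$ satisfies $\dot F_\alpha(j)\notin C_j$ if $j<m$, and $\dot F_\alpha(j)\in D$ if $j\ge m$. By (3) and the choice of $h$,
$$\sigma r\Vdash\sigma w\dot Z\sqsubset(2^\omega\setminus D_j)_j.$$
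This proves the claim. So $(a\cup a',P'')$ is a system.

**Step 3. Charts.** By symmetry it is enough to extend a given chart $(J,\Sigma)$ for $q$. Closing $\Sigma$ under finite extension of the functions $o$ gives a larger chart for $q$, so assume that $\Sigma$ is closed in this way.

Put $J_\rho=\{j\in J:s_j\subseteq\rho\}$ and $J_b=J\setminus J_\rho$. Both sets are invariant, and $\Gamma_b$ fixes $J_\rho$ pointwise. Form $J''$ by adding to $J$ a new copy $j^*$ of each $j\in J_b$, and put $j^*=j$ for $j\in J_\rho$. Define $\gamma(j^*)=(\gamma^1j)^*$. This agrees with the given action on $J_\rho$, and the stabilizer of $j^*$ is $\Gamma_{\kappa\setminus\pi[s_j]}$.

For a stem $t=(o,c)$ of $q$, let $t^*$ be its copy obtained by replacing each $\beta\in\operatorname{dom}o$ with $\pi\beta$ and each $j\in\operatorname{dom}c$ with $j^*$. Then $\gamma(t^*)=(\gamma^1t)^*$.

Let $\Sigma''$ consist of the pairs in $\Sigma$ together with all pairs
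$$\big((r,\,w^{-1}r,\,\Pi),\ \ t\cup(w^{-1}t)^*\big)\tag{6}$$
such that

- $(r,t)\in\Sigma$, where $t=(o,c)$ and $\alpha\in\operatorname{dom}o$; and
- $(w,r)$ is a witness for $(r,w^{-1}r,\Pi)$.

The union in (6) is taken componentwise. It is a stem because $t$ and $w^{-1}t$ agree on $\rho$ and on $J_\rho$.

The set $\Sigma''$ is invariant: $\gamma$ sends (6) to the pair of the same form built from $(\gamma^0r,\gamma^0t)$ and the witness (4). It satisfies (C1), because in any witness $(w,r)$ we can strengthen $r$ to an element that occurs in $\Sigma$.

To prove (C2), take a finite subfamily of $\Sigma''$ with coherent stems. Let its members from $\Sigma$ be $(p_i,u_i)$. Let its members of the form (6) be built from $r_l,t_l,w_l,\Pi_l$. Write
$$t_l=(o_l,c_l),\qquad\bar t_l=w_l^{-1}t_l=(\bar o_l,\bar c_l).$$
The stems $t_l$ and $u_i$ are together coherent, and the stems $\bar t_l$ are coherent. We construct a single $w\in\Gamma_b$ that works for all $l$.

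First choose its $\Lambda$-components. If $\beta\in b\cap\operatorname{dom}o_l$, then
$$(w_l)_\beta=o_l(\beta)\,\bar o_l(\beta)^{-1}.$$
By coherence this value is the same for all $l$ with $\beta\in\operatorname{dom}o_l$. Let $w_\beta$ be this value, and let the other $\Lambda$-components of $w$ be trivial.

Next choose its $\mathbb Z$-components so that $w$ moves the finite set
$$A=J_b\cap\bigcup_l\operatorname{dom}\bar c_l$$
off the finite set of indices occurring in the stems $t_l$ and $u_i$. To do so, take a finite subset of $b$ that meets $s_j$ for every $j\in A$. Give $w$ the $\mathbb Z$-component $N$ on this subset and $0$ elsewhere. For each $j\in A$, distinct integers $N$ give distinct points $wj$, by the form of the stabilizers. So all but finitely many $N$ work.

Now the stems $t_l$, $u_i$ and $w\bar t_l$ are together coherent. Indeed, $w\bar o_l=o_l$, and $w\bar c_l$ agrees with $c_l$ on $J_\rho$. At an index in $J_b$, either only the stems $t_l,u_i$ contribute or only the stems $w\bar t_l$ contribute.

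Put $v_l=ww_l^{-1}$. By invariance, $(v_lr_l,w\bar t_l)\in\Sigma$. So (C2) for $\Sigma$ gives
$$r=\bigwedge_ip_i\ \wedge\ \bigwedge_l(r_l\wedge v_lr_l)>0.$$

We check that $(w,r)$ is a witness for the formal meet of our family. The required inequality holds because $w(w_l^{-1}r_l)=v_lr_l$. Let $(\dot Y,\dot Z)\in\Pi_l$, and let $r_l$ separate $\dot Y$ from $w_l\dot Z$ by means of $(C_j)_j$. Since $\alpha\in\operatorname{dom}o_l$, the component $(v_l)_\alpha$ is trivial. So (3) gives
$$v_lr_l\Vdash w\dot Z\sqsubset(2^\omega\setminus C_j)_j.$$
Hence $r$ separates $\dot Y$ from $w\dot Z$. This proves (C2).

We have now obtained a condition $q''\le q,q'$.

**Step 4. Disjointness.** Choose a nonzero $r\le p_0$ and a clopen $D\ne2^\omega$ with $r\Vdash\dot F_\alpha[\dot X]\subseteq D$. Choose $h$ with $h[D]\cap D=\emptyset$, and then $\sigma=\tau(\alpha,h,m)$ with $r\wedge\sigma r>0$. Put
$$e=\big(p_0,\ p_0,\ \{(\dot X\setminus m,\ \dot X\setminus m)\}\big).$$
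By (3), $(\sigma,r\wedge\sigma r)$ is a witness for $e$, with the constant sequence $D$ giving the separation. So $e\in L$, and $e\le p_0\wedge p_0'$.

Suppose that some $(p,\bar p,\Pi)\le e$ forces $k\in\dot X\cap\dot X'$, where $k\ge m$. Since $i_0$ and $i_1$ are complete, we may assume that $p$ and $\bar p$ both force $k\in\dot X$ in $P$. Let $(w,u)$ be a witness for this triple. Then $u$ forces that $k$ belongs to both $\dot X\setminus m$ and $w(\dot X\setminus m)$. But $u$ separates these two names, a contradiction.

Thus $e\Vdash\dot X\cap\dot X'\subseteq m$. ∎

**Lemma 6.** *For $i<\lambda^+$, let $q_i\in\mathbb Q$, $\alpha_i\in a_{q_i}$ and $p_i\in P_{q_i}^+$, with the $\alpha_i$ distinct. Suppose that $P_{q_i}$ forces that $\dot X_i\subseteq\omega$ and that $\dot F_{\alpha_i}[\dot X_i]$ is nowhere dense. Then there are $i\ne j$, a condition $q\le q_i,q_j$, and a nonzero $e\le p_i\wedge p_j$ in $P_q$ forcing that $\dot X_i\cap\dot X_j$ is finite.*

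*In particular, $\mathbb Q$ is $\lambda^+$-cc.*

*Proof.* Since $\lambda^{<\lambda}=\lambda$, we may assume that the sets $a_{q_i}$ form a Δ-system with root $\rho$, and that no $\alpha_i$ is in $\rho$. Enumerate $a_{q_i}\setminus\rho$ and $P_{q_i}$ by ordinals below $\lambda$, listing $\alpha_i$ first. In terms of these enumerations, and keeping $\rho$ fixed, record

- the Boolean operations, the action of $\Gamma_{a_{q_i}}$, and the elements $[\beta,k,C]$;
- the element $p_i$ and the relation "$p\Vdash k\in\dot X_i$";
- the actual value $p\in\mathcal P(\rho)\times\lambda$ of each element with $s(p)\subseteq\rho$.

There are only $\lambda$ possible records. Two conditions $q_i,q_j$ with the same record are twins, by an isomorphism that takes $p_i$ to $p_j$ and takes $\dot X_i$ to a name equivalent to $\dot X_j$. Apply Lemma 5.

For the chain condition, use Lemma 4(1) to supply distinct coordinates $\alpha_i$, and let each $\dot X_i$ be the empty name. ∎

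## 5. Proof of Theorem 1

By Lemmas 3 and 6, $\mathbb Q$ adds no sequences of ordinals of length less than $\lambda$, and it preserves cofinalities. Let $\mathcal G\subseteq\mathbb Q$ be generic, and put
$$B=\bigcup_{q\in\mathcal G}P_q.$$
Each $P_q$ with $q\in\mathcal G$ is a regular subalgebra of $B$. By Lemma 3, any fewer than $\lambda$ members of $\mathcal G$ have a lower bound in $\mathcal G$.

**Lemma 7.** *Every maximal antichain of $B$ in $V[\mathcal G]$ belongs to $V$ and is contained in $P_q$ for some $q\in\mathcal G$. In particular, $B$ is ccc.*

*Proof.* Suppose $q_0$ forces that $\dot A$ is a maximal antichain of $\dot B$. Given $q_n$, use Lemma 3 to find $q_{n+1}\le q_n$ with the following property: for every $p\in P_{q_n}^+$, some element of $P_{q_{n+1}}$ compatible with $p$ is forced by $q_{n+1}$ to belong to $\dot A$.

Let $q$ be the union of the $q_n$, and let $A=\{p\in P_q:q\Vdash p\in\dot A\}$. Then $A$ is a maximal antichain of $P_q$. It is therefore countable, and it stays maximal in every extension of $q$. Hence $q\Vdash\dot A=A$. ∎

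It follows that, for $\nu<\lambda$, every $B$-name for a subset of $\nu$ is equivalent to a $P_q$-name from $V$, for some $q\in\mathcal G$.

Let $\mathcal H\subseteq B$ be generic over $V[\mathcal G]$, and put $W=V[\mathcal G][\mathcal H]$. This is a cofinality-preserving extension of $V$. By Lemma 4(1), it contains a function $F_\alpha$ for every $\alpha<\kappa$.

### The continuum

We have $B\subseteq[\kappa]^{<\lambda}\times\lambda$, so $|B|\le\kappa$. Since $B$ is ccc and $\kappa^{\aleph_0}=\kappa$ in $V[\mathcal G]$, we get $\mathfrak c\le\kappa$ in $W$.

Conversely, the $F_\alpha$ are distinct. Otherwise some $p\in P_q^+$ forces $\dot F_\alpha=\dot F_\beta$ with $\alpha\ne\beta$. Take $g\in G$ without fixed points and $\tau=\tau(\alpha,g,k)$ with $p\wedge\tau p>0$. By (2), this meet forces
$$g^{-1}(\dot F_\alpha(k))=\dot F_\beta(k)=\dot F_\alpha(k),$$
which is impossible. This proves (a).

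### The property (⋆)

The pairs $(q,p)$ with $p\in P_q^+$ are dense in $\mathbb Q*\dot B$. Suppose that such a pair forces that $\dot S$ and $(\dot X_\alpha)_{\alpha\in\dot S}$ form a counterexample to $(\star)$.

There are at least $\lambda^+$ ordinals $\alpha$ for which some $(q_\alpha,p_\alpha)\le(q,p)$ forces $\alpha\in\dot S$. Choose $\lambda^+$ of them. By Lemma 7 we may assume that $\alpha\in a_{q_\alpha}$ and that $(q_\alpha,p_\alpha)$ forces $\dot X_\alpha=\dot Y_\alpha$, where $\dot Y_\alpha$ is a $P_{q_\alpha}$-name.

By absoluteness, $p_\alpha$ forces in $P_{q_\alpha}$ that $\dot F_\alpha[\dot Y_\alpha]$ is nowhere dense. Making $\dot Y_\alpha$ empty below the complement of $p_\alpha$, we may assume that $1$ forces this.

Lemma 6 now gives $\alpha\ne\beta$ and a common extension of $(q_\alpha,p_\alpha)$ and $(q_\beta,p_\beta)$ forcing that $\dot X_\alpha\cap\dot X_\beta$ is finite. This contradiction proves (c).

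### Martin's axiom

In $W$, take a σ-linked poset and fewer than $\lambda$ dense subsets of it. By passing to an elementary substructure, we may assume that the poset has domain some $\nu<\lambda$. The order, a partition into countably many linked sets, and the dense sets are then coded by a bounded subset of $\lambda$. So they belong to $V[\mathcal H\cap P_q]$ for some $q\in\mathcal G$.

Choose a $P_q$-name for the poset that is forced by $1$ to be a σ-linked preorder on $\nu$. By Lemma 4(2), densely many $q'\le q$ have the property that $P_{q'}$ adds a generic filter for it over $V^{P_q}$. One such $q'$ is in $\mathcal G$. Thus $\mathrm{MA}_{<\lambda}(\sigma\text{-linked})$ holds in $W$.

Applying the axiom to the σ-centered poset for adding a pseudointersection and to the σ-linked amoeba poset gives $\mathfrak p\ge\lambda$ and $\mathrm{add}(\mathcal N)\ge\lambda$. Both cardinals are at most $\mathfrak d$. So (b) will follow once we show $\mathfrak d\le\lambda$.

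### The dominating number

We derive $\mathfrak d\le\lambda$ from $(\star)$ by Ketonen's argument. Suppose $\mathfrak d>\lambda$. We choose sets $X_\alpha$, for $\alpha<\lambda^+$, such that all their finite intersections are infinite and each $F_\alpha[X_\alpha]$ is nowhere dense. This contradicts $(\star)$.

At stage $\alpha$, let $\mathcal B$ be the family of finite intersections of the earlier sets, including $\omega$. It has size at most $\lambda$. Let $z$ be the limit of $F_\alpha$ along an ultrafilter extending $\mathcal B$, and put
$$A_n=\{k:F_\alpha(k){\restriction}n=z{\restriction}n\}.$$
For $Y\in\mathcal B$, let $f_Y(n)=\min((Y\cap A_n)\setminus n)$. Choose $f$ that exceeds each $f_Y$ infinitely often, and let
$$X_\alpha=\bigcup_n\,(A_n\cap f(n)).$$
This set meets every $Y\in\mathcal B$ in an infinite set. It is almost contained in every $A_n$, so $F_\alpha$ converges to $z$ along it. Hence $F_\alpha[X_\alpha]$ is nowhere dense. This completes the proof of (b).

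### Ultrafilters and measures

Let $\mu$ be a measure in $W$. We claim that, for all but at most $\lambda$ ordinals $\alpha<\kappa$,
$$\mu(X)=0\quad\text{whenever }F_\alpha[X]\text{ is nowhere dense}.\tag{7}$$

Otherwise there are $\varepsilon>0$ and $\lambda^+$ ordinals $\alpha$ with sets $X_\alpha$ such that $F_\alpha[X_\alpha]$ is nowhere dense and $\mu(X_\alpha)>\varepsilon$. By $(\star)$ and the Dushnik–Miller theorem $\lambda^+\to(\lambda^+,\omega)^2$, infinitely many of these sets are pairwise almost disjoint. This is impossible for a probability measure that vanishes on finite sets.

Applying (7) to two-valued measures shows that there is no nowhere dense ultrafilter.

Finally, suppose that $\mu$ is a P-measure, and let $F:\omega\to2^\omega$ be arbitrary. Enumerate the nonempty clopen sets as $O_n$, for $n<\omega$. By splitting $O_n$ into enough pieces, choose a nonempty clopen $U_n\subseteq O_n$ with $\mu(F^{-1}[U_n])\le2^{-n-2}$. The sets
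$$A_n=\omega\setminus F^{-1}[U_0\cup\dots\cup U_n]$$
have a pseudointersection $A$ with $\mu(A)\ge1/2$. Each $F[A]\cap U_n$ is finite, so $F[A]$ is nowhere dense. Thus (7) fails for every $\alpha$, a contradiction.

So there are no P-measures, and in particular no P-points. This proves (d) and Theorem 1. ∎

## 6. Proof of Corollary 2

Błaszczyk and Shelah [4] proved that there is an atomless σ-centered forcing that adds no Cohen real if and only if there is a nowhere dense ultrafilter. This gives the first assertion.

For the second, we use the known fact that a P-point in a random extension induces a P-measure in the ground model (see [5]). Here is the argument. Suppose that a condition in a measure algebra forces over $W$ that $\dot{\mathcal U}$ is a P-point. Restrict the algebra to this condition, and let $m$ be the normalized measure. In $W$, define
$$\mu(A)=m\big([\![A\in\dot{\mathcal U}]\!]\big).$$

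Let $(A_n)$ be a decreasing sequence in $W$, and put $u=\bigwedge_n[\![A_n\in\dot{\mathcal U}]\!]$. Then $m(u)=\inf_n\mu(A_n)$, and we may assume $u>0$. There are names $\dot X$ and $\dot f$ such that $u$ forces that $\dot X\in\dot{\mathcal U}$ and that $\dot X\setminus\dot f(n)\subseteq A_n$ for all $n$.

Measure algebras are ccc and $\omega^\omega$-bounding, so some $f\in W$ is forced to eventually dominate $\dot f$. The set
$$A=\bigcap_n\,(A_n\cup f(n))$$
is almost contained in each $A_n$, and $u$ forces $\dot X\subseteq^*A$. Hence $\mu(A)=\inf_n\mu(A_n)$. So $\mu$ is a P-measure in $W$, contrary to Theorem 1.

For the last assertion, take $\lambda>\aleph_1$ and add $\aleph_1$ random reals to $W$. This preserves $\mathfrak b=\mathfrak d=\lambda$ and $\mathfrak c=\kappa$, and it forces $\mathrm{cov}(\mathcal M)\le\mathrm{non}(\mathcal N)=\aleph_1$. ∎
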